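# Order one without differentiability: a randomised scheme for Lipschitz SDEs and McKean–Vlasov equations with common noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit randomised scheme for stochastic differential equations whose drift and diffusion coefficients are merely Lipschitz. It uses no derivatives and no Lévy areas, and no ellipticity is assumed. With $n^{1+\varepsilon}$ coefficient evaluations its error in the Wasserstein distance on paths is $O(n^{-1+\varepsilon})$. No algorithm has order above $1$, and none has order above $1/2$ if the driving Brownian path is prescribed. For McKean–Vlasov equations with common noise, the scheme approximates the conditional law strongly with time-stepping order $1-\varepsilon$, uniformly in the number of particles. Here only the coefficient of the common noise has to be differentiable. The proof rests on a comparison theorem for random recursions with Lipschitz coefficients.

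*MSC:* 65C30, 60H35, 65C35. *Keywords:* McKean–Vlasov equations, common noise, non-differentiable diffusion, randomised schemes, coupling.

## 1. Introduction

Let $W$ and $W^0$ be independent Wiener processes of dimensions $m_1$ and $m_0$. On $[0,1]$, consider the $\mathbb R^d$-valued equation
$$
dX_t=b(t,X_t,\mu_t)\,dt+\sigma_1(t,X_t,\mu_t)\,dW_t+\sigma_0(t,X_t,\mu_t)\,dW^0_t, \tag{1.1}
$$
where $\mu_t$ is the conditional law of $X_t$ given the common noise $W^0$. If $\sigma_0=0$ and the coefficients do not depend on the measure, (1.1) is a standard Itô equation. Its simulation has two stages.

- The law $\mu_t$ is replaced by the empirical measure of $N$ particles. Propagation of chaos controls the resulting error [6].
- Time is discretised, and the error must be controlled uniformly in $N$. Under Lipschitz conditions the Euler scheme has order $1/2$. Milstein schemes have order $1$, but need derivatives of the coefficients and iterated stochastic integrals.

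Kruse and Wu [17] showed that randomisation removes the need to differentiate the drift of a standard SDE. Biswas, Kumar, Neelima, dos Reis and Reisinger [5] proved this for (1.1), uniformly in $N$. They leave two obstacles in place. The diffusion coefficients must have Lipschitz derivatives in space and measure. Moreover, every particle requires Lévy areas, which are costly to sample and, by [7], cannot be avoided by using Brownian increments alone.

Another line of work avoids Lévy areas by allowing any coupling between the scheme and the solution. This loses nothing if the aim is to generate sample paths or to compute expectations. Cruzeiro, Malliavin and Thalmaier [10] and Davie [11, 12] obtained order one in this sense for smooth coefficients, mostly under non-degeneracy conditions. Flint and Lyons [14] obtained order $1-2/\gamma-\varepsilon$ without non-degeneracy for vector fields of smoothness $\gamma>2$, which improves on Euler when $\gamma>4$. The Euler scheme itself beats $1/2$ for smooth elliptic equations [1, 2], but not for degenerate ones, even linear ones [14, Section 1]. We know of no published scheme with order above $1/2$ for all equations with Lipschitz coefficients.

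In this article we determine the optimal order for that class.

- Every SDE with Lipschitz coefficients can be simulated with order $1-\varepsilon$ in terms of cost, in the Wasserstein distance on paths (Theorem 3.1).
- For (1.1), the coupling can leave $W^0$ unchanged and the estimate is uniform in $N$. Neither $b$ nor $\sigma_1$ needs a derivative, and no iterated integral involving a particle's own noise is sampled (Theorem 3.2).
- Order $1$ cannot be exceeded. If the Brownian path is prescribed, order $1/2$ cannot be exceeded (Theorem 3.3).

The scheme replaces the Milstein correction by a random variable with almost the same covariance and almost the same conditional mean given the Brownian increment. The replacement errors have size $h$ per step and would normally add up to $h^{1/2}$. We show that in law they add up to $h^{1-\varepsilon}$. Since neither ellipticity nor a smooth flow is available, we use the small noise in these errors for smoothing, on all dyadic time scales.

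Several ingredients have known origins. Matching conditional means and covariances is the idea behind Davie's substitute for the Lévy area [12], and dyadic coupling goes back to [16]. Our quadrature rule is inspired by Ermakov and Zolotukhin [13] and uses Christoffel sampling as in [8]. Lemma A.1 adapts the determinant argument of online row sampling [9]. The moving test function in Lemma 5.1 follows the duality idea of [18]. Stability is expressed in a Spijker-type norm as in [4, 5, 17].

**Organization.** Section 2 gives the setting, and Section 3 the scheme and the results. Section 4 contains stability and moment bounds. The results are proved in Section 5, with auxiliary facts in the appendix.

### 1.1. Notations

We write $|\cdot|$ for Euclidean and Frobenius norms, $a^\ell$ for the $\ell$-th column or coordinate of $a$, and $\|\cdot\|_p$ for the $L^p$ norm, $p\ge2$. The Wasserstein distance of order $p$ on $\mathbb R^d$ is $\mathcal W_p$. The number of steps $n\geq2$ is a power of two, $h=1/n$ and $t_k=kh$. A *path* is a vector $y=(y_0,\dots,y_n)$ with entries in $\mathbb R^d$, and $\|y\|_\infty=\max_k|y_k|$.

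Constants may depend on the data and on $p,\varepsilon,r$, but never on $n$ or $N$. We write $U\prec\alpha$ if $\|U\|_p\le C_{p,\varepsilon}n^{\varepsilon}\alpha$ for all $p$ and all $\varepsilon>0$, uniformly in any indices. Such bounds can be multiplied, and they survive maxima over polynomially many indices. BDG stands for the Burkholder–Davis–Gundy inequality.

## 2. McKean–Vlasov equations and their particle approximation

**Assumption H–1.** $X_0$ is independent of $(W,W^0)$ and has moments of all orders.

**Assumption H–2.** Each $f\in\{b,\sigma_1,\sigma_0\}$ satisfies
$$|f(t,x,\mu)-f(t,x',\mu')|\le L\big(|x-x'|+\mathcal W_2(\mu,\mu')\big).$$

**Assumption H–3.** With $\kappa=1/2$ for $f\in\{b,\sigma_1\}$ and $\kappa=1$ for $f=\sigma_0$,
$$|f(t,x,\mu)-f(t',x,\mu)|\le L\big(1+|x|+\mathcal W_2(\mu,\delta_0)\big)|t-t'|^{\kappa}.$$

Under these assumptions (1.1) has a unique solution, $\mu$ is adapted to $W^0$, and
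$$
\big\|\sup_t|X_t|\big\|_p\le C,\qquad \big\|\sup_{s\le h}|X_{t+s}-X_t|\big\|_p\le C\sqrt h; \tag{2.1}
$$
see [6, Chapter 2] and [5, Section 2].

Given $W^0$, let $U^1,\dots,U^N$ be i.i.d. with conditional law $\nu$, and let $\|U^1\|_5\le C$. Theorem 1 of [15], applied conditionally, gives
$$
\Big\|\mathcal W_2\Big(\frac1N\sum_i\delta_{U^i},\nu\Big)\Big\|_2^2\le C\varphi(N),\qquad
\varphi(N)=\begin{cases}N^{-1/2},&d<4,\\ N^{-1/2}\log(1+N),&d=4,\\ N^{-2/d},&d>4.\end{cases} \tag{2.2}
$$

## 3. Main Result

### 3.1. The Scheme

Fix an integer $r\ge1$. Let $\mathrm{He}$ be the vector of orthonormal Hermite polynomials on $\mathbb R^{m_1}$ of degrees $1,\dots,r$, and let $q$ be its length. Put
$$M=\max\big(2q,\lceil n^{2/r}\rceil\big),\qquad \gamma=\frac{q}{M-q+1}<1.$$

**A rule for one Itô integral.** Let $\mathsf B$ be an $m_1$-dimensional Wiener process. On triples $z=(s,y,\ell)\in[0,1]\times\mathbb R^{m_1}\times\{1,\dots,m_1\}$, let $\pi$ be the measure $ds\,\mathcal N(0,sI)(dy)$ times counting measure. We read a $d\times m_1$ matrix function $G(s,y)$ as the vector function $G(z)=G^\ell(s,y)$.

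Define $\psi(z)=\mathbb E\,\partial_\ell\mathrm{He}(y+\mathsf B_{1-s})\in\mathbb R^q$. By Itô's formula,
$$\mathrm{He}(\mathsf B_1)=\sum_\ell\int_0^1\psi(s,\mathsf B_s,\ell)\,d\mathsf B^\ell_s,$$
so $\int\psi\psi^\top d\pi=I$. The polynomials of degree one give $|\psi|\ge1$. Let $\pi^*$ be the probability measure $q^{-1}|\psi|^2\pi$.

Draw independent points $z_{l,j}$ and $z$ from $\pi^*$, and a standard normal $\zeta$, all independent of $\mathsf B$. Starting from the $d\times q$ matrix $\mathbf c_0=0$, set
$$
\mathbf c_{l+1}=\mathbf c_l+\frac1M\sum_{j=1}^M\frac{q}{|\psi(z_{l,j})|^2}\big(G(z_{l,j})-\mathbf c_l\psi(z_{l,j})\big)\psi(z_{l,j})^\top,\qquad 0\le l<r, \tag{3.1}
$$
$$
\mathsf Q(G)=\mathbf c_r\,\mathrm{He}(\mathsf B_1)+\zeta\sqrt{\frac{1-\gamma}{1+\gamma}}\,\frac{\sqrt q}{|\psi(z)|}\big(G(z)-\mathbf c_r\psi(z)\big). \tag{3.2}
$$
This is our substitute for $\int_0^1G(s,\mathsf B_s)\,d\mathsf B_s$.

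**The rule on a time step.** Let $t=t_k$ and $\bar W_s=W_{t+s}-W_t$. Put
$$Q=\lceil M\log n\rceil,\qquad s_i=h\big(1-(1-1/M)^i\big),\qquad h_i=s_{i+1}-s_i.$$
Then $h_i=(h-s_i)/M$ and $h-s_Q\le h^2$. For a matrix function $g(s,y)$ define
$$
I(g)=\int_0^{s_Q}g(s,\bar W_s)\,d\bar W_s,\qquad \hat I(g)=\sum_{i<Q}\mathsf Q(G_i), \tag{3.3}
$$
where $G_i(s,y)=\sqrt{h_i}\,g(s_i+h_is,\bar W_{s_i}+\sqrt{h_i}\,y)$. The $i$-th term uses fresh samples and $\mathsf B_s=(\bar W_{s_i+h_is}-\bar W_{s_i})/\sqrt{h_i}$.

**One step of the scheme.** The inputs are a state $x$ and measures $\nu=(\nu_s)_{0\le s\le h}$. Abbreviate $\sigma_u=\sigma_u(t,x,\nu_0)$. Let $V_s=W^0_{t+\lfloor s\rfloor}-W^0_t$, where $\lfloor s\rfloor$ rounds down to a multiple of $h^2$. Let $\nu_0^\ell$ be the image of $\nu_0$ under $y\mapsto y+\sqrt h\,\sigma_0^\ell(t,y,\nu_0)$. Put
$$
\Lambda_1^\ell=\frac{\sigma_0(t,x+\sqrt h\sigma_1^\ell,\nu_0)-\sigma_0}{\sqrt h},\qquad
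\Lambda_0^\ell=\frac{\sigma_0(t,x+\sqrt h\sigma_0^\ell,\nu_0^\ell)-\sigma_0}{\sqrt h},
$$
$$
g^\ell(s,y)=\sigma_1^\ell(t+s,x+\sigma_1y+\sigma_0V_s,\nu_s)-\sigma_1^\ell+\Lambda_1^\ell(V_h-V_s). \tag{3.4}
$$
Draw $\tau$ uniformly from $[0,h]$, and an independent standard normal vector $\zeta$. The increment is
$$
\begin{aligned}
\Gamma_k(x,\nu)={}&h\,b\big(t+\tau,x+\sigma_1\sqrt\tau\,\zeta+\sigma_0V_\tau,\nu_\tau\big)+\sigma_1\bar W_h+\hat I(g)\\
&+\sigma_0V_h+\sum_\ell\Lambda_0^\ell\int_0^hV_s^\ell\,dW^0_{t+s}.
\end{aligned} \tag{3.5}
$$
The particles start from independent copies of $X_0$ and evolve by
$$
\hat X^i_{k+1}=\hat X^i_k+\Gamma^i_k(\hat X^i_k,\hat\nu_k),\qquad
\hat\nu_{k,s}=\frac1N\sum_{j=1}^N\delta_{\hat X^j_k+\sigma_{1,j}\sqrt s\,\tilde\zeta^j_k+\sigma_{0,j}V_s}. \tag{3.6}
$$
Here $\sigma_{u,j}=\sigma_u(t_k,\hat X^j_k,\hat\nu_{k,0})$, the $\tilde\zeta^j_k$ are fresh standard normal vectors, and $\hat\nu_{k,0}$ is the empirical measure of the particles. The maps $\Gamma^i_k$ share $W^0$ and otherwise use independent randomness.

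For a standard SDE we take $N=1$ and delete all terms containing $\sigma_0$, $\Lambda_u$ or $V$.

#### 3.1.1. Practical implementation

Each particle needs $O(nQM)=O(n^{1+4/r}\log n)$ coefficient evaluations and random draws. The law $\pi^*$ is a fixed polynomial multiple of a Gaussian mixture and can be sampled by rejection. The integral in (3.5) is a finite sum. It requires $n^2$ increments of $W^0$ in total, generated once for all particles.

The scheme is designed to reach the optimal exponent. Its constants grow quickly with $r$ and $m_1$, and we make no claim about its efficiency at moderate accuracy.

### 3.2. The Convergence Results and Their Assumptions

**Theorem 3.1.** *Suppose that $\sigma_0=0$, that the coefficients do not depend on the measure, and that H–1 to H–3 hold. For every $p\ge2$ and $\varepsilon>0$, the solution and the scheme can be realised on one probability space so that*
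$$\big\|\max_k|X_{t_k}-\hat X_k|\big\|_p\le Ch^{1-\varepsilon}.$$

Taking $r$ large, accuracy $\delta$ therefore costs $O(\delta^{-1-\varepsilon})$, compared with $\delta^{-2}$ for the Euler scheme. In particular, the weak error is $O(h^{1-\varepsilon})$ for all Lipschitz functionals of the grid path.

For the common noise we keep the differentiability condition of [5].

**Assumption H–4.** $\sigma_0$ is differentiable in $x$ and Lions differentiable in $\mu$. The derivatives $\partial_x\sigma_0(t,x,\mu)$ and $\partial_\mu\sigma_0(t,x,\mu,y)$ are Lipschitz in $(x,\mu,y)$, uniformly in $t$.

**Theorem 3.2.** *Let H–1 to H–4 hold. For every $\varepsilon>0$,*
$$\max_k\big\|\mathcal W_2(\mu_{t_k},\hat\nu_{k,0})\big\|_2\le C\big(h^{1-\varepsilon}+\varphi(N)^{1/2}\big).$$
*Moreover, on an extension of the probability space there are processes $X^1,\dots,X^N$, independent given $W^0$, such that each $(W^0,X^i)$ has the law of $(W^0,X)$ and*
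$$\max_i\big\|\max_k|X^i_{t_k}-\hat X^i_k|\big\|_2\le C\big(h^{1-\varepsilon}+\varphi(N)^{1/2}\big).$$

The first estimate involves no coupling. It concerns the given realisation of the common noise.

For the lower bounds, take $d=m_1=4$ and the equations
$$
dX_t=\mathrm{diag}\big(1,1,1,\phi(X^1_t,X^2_t,X^3_t)\big)\,dW_t,\qquad X_0=0, \tag{3.7}
$$
where $\phi$ is $1$-Lipschitz and $|\phi|\le1$.

**Theorem 3.3.** *There is $c>0$ with the following property. Consider any randomised algorithm that evaluates $\phi$ at no more than $n$ adaptively chosen points and returns $\hat X\in\mathbb R^4$.*

1. *For some $\phi$, $\mathcal W_1(\mathrm{Law}(\hat X),\mathrm{Law}(X_1))\ge c/n$.*
2. *For some $\phi$, $\|\hat X-X_1\|_2\ge c/\sqrt n$, even if the algorithm is given the whole path of $W$.*

**Remark 3.4.** Part 2 shows that the coupling in Theorem 3.1 is necessary. Reading $W$ in (3.7) as a common noise, it also explains why $\sigma_0$, whose driving path is kept fixed, needs more regularity than $\sigma_1$. Compared with [5], we lose $\varepsilon$ in the order and assume all moments of $X_0$. Our couplings are not constructive.

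## 4. Stability and Moment Bounds

Let $X_0,W^0,\omega_0,\dots,\omega_{n-1}$ be independent, where $\omega_k$ collects all other randomness used in step $k$. Let $\mathcal F_k$ be generated by $X_0$, $W^0|_{[0,t_k]}$ and $\omega_0,\dots,\omega_{k-1}$, and write $\mathbb E_k=\mathbb E[\,\cdot\,|\mathcal F_k]$.

A *step* $G=(G_k)$ consists of jointly measurable random maps $G_k:\mathbb R^d\to\mathbb R^d$ determined by $W^0|_{[0,t_{k+1}]}$ and $\omega_k$. Its *chain* is $Y_{k+1}=Y_k+G_k(Y_k)$, $Y_0=X_0$.

**Definition 4.1.** We write $G=\mathcal O(\alpha)$ if, for each $p$ and all $x$,
$$\mathbb E[|G_k(x)|^p|W^0]^{1/p}\le\alpha\,\Theta\,(1+|x|),$$
where $\Theta$ is a function of $W^0$ with moments of all orders bounded uniformly in $k$ and $n$. We call $G$ *Lipschitz* if, for each $p$,
$$\mathbb E_k[|G_k(x)-G_k(y)|^p]^{1/p}\le C_p\sqrt h\,|x-y|,\qquad|\mathbb E_k[G_k(x)-G_k(y)]|\le Ch|x-y|.$$
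We call it *regular* if it is Lipschitz, $G=\mathcal O(\sqrt h)$ and $\mathbb E_kG_k=\mathcal O(h)$.

If $G=\mathcal O(\alpha)$ and $U$ is $\mathcal F_k$-measurable, then $\|G_k(U)\|_p\le C\alpha(1+\|U\|_{2p})$. We call $\mathcal F_{k+1}$-measurable variables $R_k$ a *perturbation of size $\alpha$* if $\|R_k\|_p\le C\alpha\sqrt h$ and $\|\mathbb E_kR_k\|_p\le C\alpha h$.

**Lemma 4.2.** *Let $U_{k+1}=U_k+\Delta_k+R_k$, where $U_0$ is $\mathcal F_0$-measurable and $\Delta_k,R_k$ are $\mathcal F_{k+1}$-measurable. Suppose that $\mathbb E_k[|\Delta_k|^p]^{1/p}\le C\sqrt h|U_k|$ and $|\mathbb E_k\Delta_k|\le Ch|U_k|$. Then*
$$
\big\|\max_k|U_k|\big\|_p\le C\Big\|\max_k\Big|U_0+\sum_{j<k}R_j\Big|\Big\|_p. \tag{4.1}
$$
*If $R$ is a perturbation of size $\alpha$, then (4.1) is at most $C(\|U_0\|_p+\alpha)$, and*
$$\|U_k-U_j\|_p\le C(\|U_0\|_p+\alpha)\sqrt{|k-j|h}.$$
*The same holds from any starting time.*

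*Proof.* Let $u_k=\|\max_{j\le k}|U_j|\|_p$, and let $a$ be the norm on the right of (4.1). Split $\Delta_j$ into its conditional mean and a martingale difference. The BDG and Minkowski inequalities give $u_k^2\le Ca^2+Ch\sum_{j<k}u_j^2$, and Gronwall's lemma gives (4.1). Splitting $R_j$ in the same way proves the other assertions. ∎

Taking $R_k=G_k(0)$ shows that the chain of a regular step has bounded moments of all orders. Chains of regular steps that differ by a perturbation of size $\alpha$ stay within $C\alpha$ of each other.

From now on fix $p\geq2$ and $\varepsilon\in(0,1)$, and put $\rho=h^{1-\varepsilon}$. To *mollify* a step is to convolve it in $x$ with a smooth probability density supported in the ball of radius $\rho$. This preserves the properties in Definition 4.1 and changes a Lipschitz step by a perturbation of size $\rho$. A mollified Lipschitz step satisfies, for $i\ge1$ and every $p'$,
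$$
\mathbb E_k[|\nabla^iG_k(x)|^{p'}]^{1/p'}\le C\sqrt h\,\rho^{1-i},\qquad|\mathbb E_k\nabla^iG_k(x)|\le Ch\rho^{1-i}. \tag{4.2}
$$
By Lemma 4.2, the Jacobians $J_{j,k}=\partial Y_k/\partial Y_j$ of its chain satisfy
$$
J_{j,k}-I\prec\sqrt{(k-j)h},\qquad|\mathbb E_jJ_{j,k}-I|\le C(k-j)h. \tag{4.3}
$$

## 5. Proof of the Main Results

### 5.1. Distances, smoothing and interpolation

For random paths $Y,Y'$, let $\mathbb W_p(Y,Y')$ be the infimum of $\|\,\|Y-Y'\|_\infty\|_p$ over couplings of $(W^0,Y)$ and $(W^0,Y')$ in which the two copies of $W^0$ coincide. By gluing, $\mathbb W_p$ satisfies the triangle inequality.

Write $[j]_l=2^l\lfloor j/2^l\rfloor$. With fresh independent standard normal vectors $\gamma_{l,i}$, define the random path
$$Z_j=\sum_{l=0}^{1+\log_2n}\gamma_{l,[j]_l}.$$
It has a density, and $\|\,\|Z\|_\infty\|_p\le C\log n$. For bounded measurable $f(w,y)$, put $\bar f(w,y)=\mathbb Ef(w,y+\rho Z)$.

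Every path satisfies $v_j=v_0+\sum_l(v_{[j]_l}-v_{[j]_{l+1}})$. A shift of $Z$ by $v$ is therefore produced by a shift of the $\gamma_{l,i}$ of squared length
$$\|v\|_*^2=|v_0|^2+\sum_{l\ge0}\ \sum_{i\text{ odd},\ i2^l\le n}|v_{i2^l}-v_{(i-1)2^l}|^2.$$
Differentiating the Gaussian density gives, for derivatives in $y$,
$$
|\nabla^i\bar f(v^1,\dots,v^i)|\le C_i\,\rho^{-i}\sup|f|\prod_{l\le i}\|v^l\|_*. \tag{5.1}
$$

**Lemma 5.1.** *Let $Y^\theta$, $0\le\theta<1$, be random paths with uniformly bounded moments of all orders. Let $\mathsf T^\theta$ be random paths with $\|\mathsf T^\theta\|_\infty\prec h$ uniformly in $\theta$. Suppose that, for every bounded measurable $f$,*
$$
\frac d{d\theta}\mathbb E\bar f(W^0,Y^\theta)=\frac1{1-\theta}\mathbb E\big[\nabla\bar f(W^0,Y^\theta)\cdot\mathsf T^\theta\big]+O(h^{2p}\sup|f|). \tag{5.2}
$$
*Then $\mathbb W_p(Y^0,Y^{\theta_*})\le C\rho\log n$, where $\theta_*=1-h^{2p+1}$.*

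*Proof.* Let $\mathcal K$ be a compact set of pairs $(w,y)$, with sections $\mathcal K_w$. Take a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty]$. With distances measured in $\|\cdot\|_\infty$, set
$$f_\theta(w,y)=\chi\big(\rho^{-1}\mathrm{dist}(y,\mathcal K_w)+\log(1-\theta)\big).$$
Then $\partial_\theta f_\theta=|\chi'|/(1-\theta)$, and $|\nabla f_\theta\cdot v|\le|\chi'|\,\|v\|_\infty/\rho$ for almost every $y$. Hence
$$\frac d{d\theta}\mathbb E\bar f_\theta(W^0,Y^\theta)\ge-\frac C{1-\theta}\,\mathbb E\big(\|\mathsf T^\theta\|_\infty/\rho-1\big)_+-Ch^{2p}.$$
The expectation on the right is smaller than every power of $h$. Integrating, we obtain
$$\mathbb P\big((W^0,Y^0+\rho Z)\in\mathcal K\big)\le\mathbb P\big(\mathrm{dist}(Y^{\theta_*}+\rho Z,\mathcal K_{W^0})\le C\rho\log n\big)+Ch^{2p}.$$
By Strassen's theorem (A.2), outside an event of probability $Ch^{2p}$ the two smoothed paths can be coupled within $C\rho\log n$ and with the same $W^0$. The remaining mass has equal $W^0$-marginals, so it can also be coupled with the same $W^0$. By the Cauchy–Schwarz inequality it contributes at most $Ch$ in $L^p$. Removing $\rho Z$ costs another $C\rho\log n$. ∎

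### 5.2. Fluctuations of the covariance

The next lemma is the heart of the proof. Consider a chain
$$
Y_{k+1}=Y_k+\Psi_k(Y_k)+\sum_{c\in\mathcal C_k}S_c(Y_k)\,\eta_c, \tag{5.3}
$$
where the index sets $\mathcal C_k$ are disjoint and $|\mathcal C_k|\le n^2$. The $\eta_c$ are independent standard normal variables, and $\omega_k$ now denotes the rest of the randomness of step $k$. The maps $\Psi_k$ and $S_c$ do not depend on $\eta$. We assume the following.

- (a) $\Psi$ is regular. Each $S_c$, and also $\sum_{c\in\mathcal C_k}S_c\eta_c$, is Lipschitz and $\mathcal O(h)$. All these maps are mollified.
- (b) The scalars $\beta_c$, $c\in\mathcal C_k$, are functions of $\omega_k$. They are independent and centred, with bounded moments of all orders. Together they are independent of $W^0$ and $(S_c(\cdot))_{c\in\mathcal C_k}$.

The map $\Psi_k$ may depend on the $\beta_c$ in any way. Write $\partial_c=\partial/\partial\eta_c$.

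**Lemma 5.2.** *There is a random path $\mathsf T$ with $\|\mathsf T\|_\infty\prec h$ such that, for every bounded measurable $f$,*
$$\mathbb E\sum_c\beta_c\,\partial_c^2\big[\bar f(W^0,Y)\big]=\mathbb E\big[\nabla\bar f(W^0,Y)\cdot\mathsf T\big].$$

*Proof.* For random paths, write $\mathsf T\equiv\mathsf T'$ if $\mathbb E[\nabla\bar f(W^0,Y)\cdot(\mathsf T-\mathsf T')]=0$ for all $f$. By Gaussian integration by parts, we must show that $\sum_c\beta_c\eta_c\,\partial_cY$ is equivalent to a path of size $\prec h$.

Let $k(c)$ be the step containing $c$, and order the indices so that $k(c)$ is non-decreasing. Abbreviate $S_c=S_c(Y_{k(c)})$. Let $\mathcal J_jv$ be the path that equals $J_{j,l}v$ at times $l\ge j$ and $0$ before. Thus $\partial_cY=\mathcal J_{k(c)+1}S_c$. For a vector $z=(z_i)$, write $\eta(z)=\sum_iz_i\eta_i$ and $\partial_z=\sum_iz_i\partial_i$.

We use two families of $\sigma$-fields.

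- $\mathcal E_a$ is generated by $X_0$, $W^0$, all $\omega_k$, and the $\eta_c$ with $k(c)<a$.
- For $c\in\mathcal C_k$, $\mathcal G_c$ is generated by $X_0$, $W^0$, all of $\eta$, the $\omega_j$ with $j<k$, the maps $S_i(\cdot)$ with $i\in\mathcal C_k$, and the $\beta_i$ with $i<c$.

By (b), the $\beta_c$ are martingale differences for $(\mathcal G_c)$. So BDG shows that, for $\mathcal G_c$-measurable $x_c$,
$$
\Big(\sum_c|x_c|^2\Big)^{1/2}\prec\alpha\quad\Longrightarrow\quad\sum_c\beta_cx_c\prec\alpha. \tag{5.4}
$$

*Step 1: remainders.* Let $B=\{a,\dots,e-1\}$ be a dyadic block of steps, of duration $H=(e-a)h$. Put $\mathcal C_B=\bigcup_{k\in B}\mathcal C_k$. A random path $\mathsf R$ is a *$B$-remainder* if

- $\mathsf R_j=0$ for $j\le a$, and $\mathsf R_j\prec h$ for $a<j<e$;
- $\mathsf R_j=J_{e,j}\mathsf R_e$ for $j\ge e$;
- $\mathsf R_e$ is $\mathcal F_e$-measurable, $\mathsf R_e\prec h\sqrt H$ and $\mathbb E_a\mathsf R_e\prec hH$.

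A sum of remainders, one for each of the $1/H$ blocks of duration $H$, has size $\prec h$. Indeed, at each time at most one block is unfinished. The contribution of the finished blocks solves the linearised recursion with forcing terms $\mathsf R_e$. By BDG, the partial sums of these terms are $\prec H^{-1/2}h\sqrt H+H^{-1}hH$. The claim now follows from (4.1).

*Step 2: controls.* A family $z=(z_c)_{c\in\mathcal C_B}$ of vectors $z_c\in\mathbb R^{\mathcal C_B}$ is *admissible on $B$* if there are numbers $w_c\ge0$ and vectors $\bar S_c$ with the following properties. The triple $(z_c,w_c,\bar S_c)$ is measurable for both $\mathcal E_a$ and $\mathcal G_c$, and
$$
z_{c,i}=0\ \text{ for }i>c,\qquad|z_c|^2\le w_c,\qquad|z_{c,i}|\le w_i,\qquad\sum_cw_c\prec1, \tag{5.5}
$$
$$
\Big|\sum_iz_{c,i}\bar S_i-\bar S_c\Big|\le h^4,\qquad\bar S_c-S_c\prec h\sqrt H. \tag{5.6}
$$

To construct such a family, define the *predictor* of $B$ by $\bar Y_a=Y_a$ and $\bar Y_{k+1}=\bar Y_k+\Psi_k(\bar Y_k)$. Put $\bar S_c=S_c(\bar Y_{k(c)})$. Lemma 4.2 gives $Y_k-\bar Y_k\prec\sqrt{hH}$ on $B$, and so $\bar S_c-S_c\prec h\sqrt H$. Applying Lemma A.1 to $(\bar S_c)_{c\in\mathcal C_B}$ with $\delta=h^4$ gives an admissible family $z^B$.

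For admissible $z$, the variable $\eta(z_c)$ is $\mathcal N(0,|z_c|^2)$ given $\mathcal E_a$. Hence $\sum_c\eta(z_c)^2\prec1$. Define
$$v(z)=\sum_{c\in\mathcal C_B}\beta_c\,\eta(z_c)\,S_c.$$
By (5.4), $v(z)\prec h$. Since $\mathcal F_a\subset\mathcal G_c$, we also have $\mathbb E_av(z)=0$.

*Step 3: changing the controls.* We claim that, if $z$ and $z'$ are admissible on $B$, then
$$
\mathcal J_ev(z)\equiv\mathcal J_ev(z')+\text{a }B\text{-remainder}. \tag{5.7}
$$
For any smooth functional $\Phi$ of the chain, integration by parts gives
$$
\mathbb E[\eta(z'_c)\,\partial_{z_c}\Phi\,|\,\mathcal E_a]=\mathbb E[\partial_{z_c}\partial_{z_c'}\Phi\,|\,\mathcal E_a]=\mathbb E[\eta(z_c)\,\partial_{z'_c}\Phi\,|\,\mathcal E_a]. \tag{5.8}
$$
Put
$$K(z,z')=\sum_c\beta_c\,\eta(z'_c)\big(\partial_{z_c}Y-\mathcal J_eS_c\big).$$
Since $\beta_c$ is $\mathcal E_a$-measurable, (5.8) with $\Phi=\bar f(W^0,Y)$ yields
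$$\mathcal J_ev(z)-\mathcal J_ev(z')\equiv\mathsf R:=K(z,z')-K(z',z).$$
Taking $\Phi=Y_e$ in (5.8), and using $\mathbb E_av(z)=\mathbb E_av(z')=0$, we get $\mathbb E_a\mathsf R_e=0$.

It remains to bound $K(z,z')$. Let $u_i=\sum_{c\ge i}\beta_c\,\eta(z_c')z_{c,i}$. Since $|z_{c,i}|\le w_i$, (5.4) gives $u_i/w_i\prec1$, with the convention $0/0=0$. Therefore $\sum_i|u_i|\prec1$. For $a<j<e$,
$$K(z,z')_j=\sum_iu_i\,\partial_iY_j\prec h.$$
At the end of the block,
$$K(z,z')_e=\sum_iu_i\big(\partial_iY_e-\bar S_i\big)+\sum_c\beta_c\,\eta(z'_c)\Big(\sum_iz_{c,i}\bar S_i-S_c\Big).$$
The first sum is $\prec h\sqrt H$ by (4.3) and (5.6). The second is $\prec h\sqrt H$ by (5.4) and (5.6). The other properties of a remainder are immediate, so (5.7) holds.

*Step 4: passing through the scales.* First let $B=\{k\}$. Then $\bar S_c=S_c$, so $\partial_{z^B_c}Y=\partial_cY+\mathcal J_{k+1}o_c$ with $|o_c|\le h^4$. Apply (5.8) with $z'_c$ equal to the $c$-th unit vector. This gives
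$$\sum_{c\in\mathcal C_k}\beta_c\eta_c\,\partial_cY\equiv\mathcal J_{k+1}v(z^B)-\mathcal J_{k+1}\sum_{c\in\mathcal C_k}\beta_c\eta_co_c.$$
The last sum is $\prec h^2$, so the last term is a $B$-remainder.

Next let $B$ have halves $B'$ and $B''$, with $B'$ ending at time $e'$. Let $\tilde z$ be the family obtained from Lemma A.1 on $\mathcal C_{B''}$, using the predictor of $B$. It is admissible on $B''$. The predictors of $B$ and $B'$ agree on $B'$, so the union of $z^{B'}$ and $\tilde z$ is admissible on $B$. We make three replacements.

1. By (5.7) on $B''$, replace $\mathcal J_ev(z^{B''})$ by $\mathcal J_ev(\tilde z)$.
2. Replace $\mathcal J_{e'}v(z^{B'})$ by $\mathcal J_ev(z^{B'})$. The difference is a $B$-remainder by (4.3), because $v(z^{B'})\prec h$ is $\mathcal F_{e'}$-measurable.
3. By (5.7) on $B$, replace the union of $z^{B'}$ and $\tilde z$ by $z^B$.

Thus, up to remainders,
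$$\mathcal J_{e'}v(z^{B'})+\mathcal J_ev(z^{B''})\equiv\mathcal J_ev(z^B).$$
After $\log_2n$ generations we are left with $\mathcal J_nv(z^{\{0,\dots,n-1\}})\prec h$ and a bounded number of remainders for each dyadic block. Step 1 completes the proof. ∎

### 5.3. A comparison theorem

**Proposition 5.3.** *Let $\xi_k$ be a function of $\omega_k$. Let $F$ be a regular step that depends on $\omega_k$ only through $\xi_k$. Let $D,D'$ be Lipschitz and $\mathcal O(h)$, with*
$$\mathbb E[D_k(x)|W^0,\xi_k]=\mathbb E[D'_k(x)|W^0,\xi_k]=0.$$
*Put $\Sigma_k=\mathbb E[D_kD_k^\top|W^0]$, define $\Sigma'_k$ likewise, and assume $|\Sigma-\Sigma'|^{1/2}=\mathcal O(h^{3/2})$. Then the chains $Y,Y'$ of $F+D$ and $F+D'$ satisfy*
$$\mathbb W_p(Y,Y')\le C\rho\log^2n.$$

*Proof.* In Steps 1 and 2 we mollify $F$ and $D$, which moves each chain by at most $C\rho$. We write $\Phi=\bar f(W^0,Y^\theta)$.

*Step 1: inserting Gaussian multipliers.* We compare $F+D$ with $F+\zeta D$, where the $\zeta_k$ are fresh standard normal scalars. Write $\zeta_k=(\zeta_k'+\eta_k)/\sqrt2$ with independent standard normal $\zeta'_k,\eta_k$. Let $\iota_k$ be independent indicators with mean $1-\theta$. Let $Y^\theta$ be the chain of
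$$F_k+(1-\iota_k+\iota_k\zeta_k)D_k.$$
Denote by $\phi_k(s)$ the value of $\Phi$ when the multiplier of $D_k$ is replaced by the number $s$. Then
$$\frac d{d\theta}\mathbb E\Phi=\sum_k\mathbb E[\phi_k(1)-\phi_k(\zeta_k)].$$
Also $\mathbb E\phi_k'(0)=0$. Indeed, at $s=0$ the path depends on $\omega_k$ only through $\xi_k$, and $D_k$ is centred given $(W^0,\xi_k)$.

Fix an integer $R\geq3$. The functional $\phi\mapsto\phi(1)-\mathbb E\phi(\zeta)-\phi'(0)$ vanishes on polynomials of degree at most two. On polynomials of degree at most $R$, it is therefore a linear combination of the functionals
$$\mathbb E\phi^{(j)}(\zeta)=2^{(j-2)/2}\,\mathbb E[\mathrm h_{j-2}(\zeta')\phi''(\zeta)],\qquad3\le j\le R,$$
where $\mathrm h_j$ is the monic Hermite polynomial of degree $j$. So on these polynomials it equals $\mathbb E[\beta(\zeta')\phi''(\zeta)]$, for a polynomial $\beta$ with $\mathbb E\beta(\zeta')=0$. Since $\partial_{\eta_k}^2\Phi=\iota_k\phi_k''(\zeta_k)/2$, Taylor's formula gives
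$$
\frac d{d\theta}\mathbb E\Phi=\frac2{1-\theta}\sum_k\mathbb E\big[\beta(\zeta'_k)\,\partial^2_{\eta_k}\Phi\big]+O\Big(n\sup_{k,s}\mathbb E|\phi_k^{(R+1)}(s)|\Big). \tag{5.9}
$$

To bound the last term, let $U^{(j)}$ be the $j$-th derivative of the path in $s$. It vanishes up to time $k$. At time $k+1$ it equals $D_k(Y_k)$ if $j=1$, and $0$ otherwise. After that it solves the linearised recursion, forced by terms
$$\nabla^iG_l(Y_l)\big(U_l^{(j_1)},\dots,U_l^{(j_i)}\big),\qquad i\ge2,\quad j_1+\dots+j_i=j,$$
where $G$ is the step of $Y^\theta$. By (4.2) and induction on $j$, these form a perturbation of size $h^j\rho^{1-j}$. Lemma 4.2 gives, uniformly in $s$ and for all $p'$ and $l,l'>k$,
$$\|U_l^{(j)}\|_{p'}\le Ch^j\rho^{1-j},\qquad\|U^{(j)}_l-U^{(j)}_{l'}\|_{p'}\le Ch^j\rho^{1-j}\sqrt{|l-l'|h}.$$
At each scale in $\|\cdot\|_*$, at most one increment straddles the jump at time $k+1$. Hence $\|U^{(j)}\|_*\prec h^j\rho^{1-j}$. The chain rule and (5.1) now give
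$$\phi_k^{(R+1)}(s)\prec(h/\rho)^{R+1}\sup|f|.$$
For $R$ large, the last term of (5.9) is therefore $O(h^{2p}\sup|f|)$.

Lemma 5.2 applies to the sum in (5.9), with $S_k=\iota_kD_k/\sqrt2$ and $\beta_k=\beta(\zeta_k')$. This gives (5.2). Moreover, $Y^{\theta_*}=Y^1$ outside an event of probability $h^{2p}$. By Lemma 5.1, $\mathbb W_p(Y^0,Y^1)\le C\rho\log n$.

*Step 2: averaging the covariance.* Take independent copies $\omega^i_k$ of $\omega_k$, keeping the same $W^0$. Let $Y^{(K)}$ be the chain of
$$
F_k(x,\omega_k^1)+K^{-1/2}\sum_{i=1}^K\zeta_{k,i}\,D_k(x,\omega^i_k), \tag{5.10}
$$
where the $\zeta_{k,i}$ are fresh standard normal scalars. Step 1 ended at $Y^{(1)}$. We now compare $Y^{(K)}$ with $Y^{(2K)}$ for $K\le n^2/2$.

In each step, take copies $\omega^{i,+},\omega^{i,-}$ and independent fair signs $\epsilon_i$, for $i\le K$. Let $Y^\theta$ be the chain of
$$F(x,\omega^{1,\epsilon_1})+\sum_{i,\pm}\Big(\sqrt{\tfrac{1-\theta}{2K}}\,\eta_{i,\pm}+\sqrt{\tfrac{\theta(1\pm\epsilon_i)}{2K}}\,\zeta'_{i,\pm}\Big)D(x,\omega^{i,\pm}),$$
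where all $\eta_{i,\pm},\zeta'_{i,\pm}$ are independent standard normal variables. Jointly with $W^0$, the chain $Y^1$ has the law of $Y^{(K)}$, and $Y^0$ has the law of $Y^{(2K)}$.

Given the signs, the multipliers are Gaussian with variances $(1\pm\theta\epsilon_i)/(2K)$. The heat equation therefore gives
$$\frac d{d\theta}\mathbb E\Phi=\frac1{2(1-\theta)}\sum_{k,i,\pm}\mathbb E\big[\pm\epsilon_{k,i}\,\partial^2_{\eta_{k,i,\pm}}\Phi\big].$$
Apply Lemma 5.2 to the terms with sign $+$, absorbing the other terms of the step into $\Psi$. Then do the same for the sign $-$. The constants are uniform in $K$ and $\theta$, and we obtain (5.2).

The steps of $Y^{\theta_*}$ and $Y^1$ differ by a perturbation of size $h$. By Lemma 5.1, each doubling costs $C\rho\log n$. After $2\log_2n$ doublings we reach $K=n^2$, and we then remove the mollification.

*Step 3: conclusion.* The same argument applies to $D'$. It remains to compare the two unmollified chains (5.10) with $K=n^2$. Put
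$$\hat\Sigma_k(x)=\frac1K\sum_i(D_kD_k^\top)(x,\omega^i_k),$$
and define $\hat\Sigma'_k$ likewise. Jointly with $W^0$, the two chains have the same laws as those of
$$F(x,\omega^1)+\hat\Sigma(x)^{1/2}\zeta\qquad\text{and}\qquad F(x,\omega^1)+\hat\Sigma'(x)^{1/2}\zeta,$$
where $\zeta$ is standard normal in $\mathbb R^d$. Both steps are regular by (A.3).

Given $W^0$, the matrices $\hat\Sigma$ and $\hat\Sigma'$ are averages of $n^2$ independent terms. Hence $|\hat\Sigma-\Sigma|^{1/2}$ and $|\hat\Sigma'-\Sigma'|^{1/2}$ are $\mathcal O(h^{3/2})$. By the hypothesis and (A.3), the two steps differ by a centred term that is $\mathcal O(h^{3/2})$. This is a perturbation of size $h$, and Lemma 4.2 finishes the proof. ∎

### 5.4. Consistency of the Scheme

**Lemma 5.4.** *Let $g$ be deterministic, with $|g(s,y)|\le\alpha(1+|y|/\sqrt h)$. Then $I(g)$ and $\hat I(g)$ are linear in $g$ and centred, and for every $p$:*

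1. $\|I(g)\|_p+\|\hat I(g)\|_p\le C\alpha\sqrt h$;
2. $|\mathbb E\,\hat I(g)\hat I(g)^\top-\mathbb E\,I(g)I(g)^\top|\le Ch^2\,\mathbb E|I(g)|^2$;
3. $\|\mathbb E[\hat I(g)-I(g)|\bar W_h]\|_p\le C\alpha h^{3/2}$.

*Proof.* We first study $\mathsf Q(G)$. Put
$$\mathbf c^*=\int G\psi^\top d\pi,\qquad R=\int GG^\top d\pi-\mathbf c^*\mathbf c^{*\top},\qquad\mathbf e_l=\mathbf c_l-\mathbf c^*,\qquad v_l=\mathbb E\,\mathbf e_l\mathbf e_l^\top.$$
Given $\mathbf c_l$, each summand $U$ in (3.1) has mean $-\mathbf e_l$, and
$$\mathbb E\,UU^\top=q\int(G-\mathbf c_l\psi)(G-\mathbf c_l\psi)^\top d\pi=q(R+\mathbf e_l\mathbf e_l^\top).$$
So $\mathbb E\,\mathbf c_{l+1}=\mathbf c^*$ and $v_{l+1}=M^{-1}(qR+(q-1)v_l)$. The fixed point of this recursion is $\gamma R$. Since $M^{-r}\le h^2$, we get $|v_r-\gamma R|\le Ch^2\int|G|^2d\pi$. From (3.2),
$$
\begin{aligned}
\mathbb E\,\mathsf Q\mathsf Q^\top&=\mathbf c^*\mathbf c^{*\top}+v_r+\frac{1-\gamma}{1+\gamma}(R+v_r)\\
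&=\int GG^\top d\pi+\frac2{1+\gamma}(v_r-\gamma R).
\end{aligned} \tag{5.11}
$$
Also $\mathbb E[\mathsf Q|\mathsf B]=\mathbf c^*\mathrm{He}(\mathsf B_1)$. By Itô's isometry, this is the projection of $\int G\,d\mathsf B$ onto the polynomials in $\mathsf B_1$ of degree at most $r$. Finally, $|\psi|\ge1$, the matrices $\psi\psi^\top/|\psi|^2$ are bounded, and $r$ is fixed. Therefore $\|\mathsf Q(G)\|_p\le C\sup|G(s,y)|/(1+|y|)$.

Let $I_i$ be the part of $I(g)$ over $[s_i,s_{i+1}]$, and let $\hat I_i=\mathsf Q(G_i)$. Both are martingale differences in $i$, with $L^p$ norms at most $C\alpha\sqrt{h_i}$. This gives part 1. Summing (5.11) over $i$ gives part 2.

For part 3, condition on $\bar W|_{[0,s_i]}$. Then $u(\mathsf B_1)=\mathbb E[\hat I_i-I_i|\mathsf B_1]$ has no Hermite component of degree at most $r$. The normalised increment $(\bar W_h-\bar W_{s_i})/\sqrt{h-s_i}$ has correlation $M^{-1/2}$ with $\mathsf B_1$. Given $\mathsf B_1$, it is independent of $\hat I_i-I_i$. By (A.4), conditioning on it gives
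$$\|\mathbb E[\hat I_i-I_i|\bar W_h]\|_p\le CM^{-(r+1)/2}\alpha\sqrt{h_i}.$$
It remains to use $\sum_i\sqrt{h_i}\le2\sqrt{hM}$ and $M^{-r/2}\le h$. ∎

Let $\hat Y$ be the chain of $\Gamma_k(\cdot,\mu_{t_k+\cdot})$. This is the scheme run with the exact conditional laws.

**Proposition 5.5.** *Under H–1 to H–4, $\mathbb W_p\big((X_{t_k})_k,\hat Y\big)\le C\rho\log^2n$.*

*Proof.* Write $t=t_k$ and $\bar V=\sup_s|V_s|$. For two inputs $(x,\nu)$ and $(x',\nu')$, put $\Delta=|x-x'|+\mathcal W_2(\nu_0,\nu_0')$. Assumption H–2 gives
$$
\begin{gathered}
|\Lambda_u^\ell-\Lambda_u'^\ell|\le Ch^{-1/2}\Delta,\\
|g-g'|(s,y)\le C\big(1+|y|+h^{-1/2}\bar V\big)\Delta+C\,\mathcal W_2(\nu_s,\nu'_s).
\end{gathered} \tag{5.12}
$$
Now take $\nu=\mu_{t+\cdot}$. By H–2, H–3 and (2.1), $\Lambda_u^\ell=\mathcal O(1)$ and
$$|g(s,y)|\le\sqrt h\,\Theta\,(1+|x|)(1+|y|/\sqrt h),$$
with $\Theta$ as in Definition 4.1. We apply Lemma 5.4 conditionally on $W^0$.

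*The comparison.* Let $\xi_k=\bar W_h$, and put
$$P=\mathbb E[I(g)|W^0,\xi_k],\qquad P'=\mathbb E[\hat I(g)|W^0,\xi_k].$$
Let $\bar b$ be the average over $(\tau,\zeta)$ of the value of $b$ in (3.5). Define
$$F=h\bar b+\sigma_1\bar W_h+\sigma_0V_h+\sum_\ell\Lambda_0^\ell\int_0^hV^\ell_s\,dW^0_{t+s}+P,$$
$$D=I(g)-P,\qquad D'=\hat I(g)-P'.$$
All terms except $h\bar b$ are centred given $\mathcal F_k$. By (5.12) and part 1 of Lemma 5.4, $F$ is regular, and $D,D'$ are Lipschitz and $\mathcal O(h)$. Part 3 gives $P-P'=\mathcal O(h^2)$. Since
$$\Sigma-\Sigma'=\mathbb E[II^\top-\hat I\hat I^\top|W^0]-\mathbb E[PP^\top-P'P'^\top|W^0],$$
part 2 gives $|\Sigma-\Sigma'|^{1/2}=\mathcal O(h^{3/2})$. So Proposition 5.3 applies. It suffices to show that $\hat Y$ and $X$ are within $Ch$ of the chains of $F+D'$ and $F+D$, respectively.

*The scheme.* The difference $\Gamma_k-F-D'$ is the sum of $P'-P$ and the drift sampling error. The latter is centred, and it is $\mathcal O(h^{3/2})$ by H–2, H–3 and (2.1). Together they form a perturbation of size $h$.

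*The solution.* Take $x=X_t$, and let $O(\cdot)$ refer to $L^{p'}$ norms for all $p'$. The variable $\tilde X_s=X_t+\sigma_1\bar W_s+\sigma_0V_s$ satisfies $X_{t+s}-\tilde X_s=O(h)$.

Replacing $X_{t+s}$ by $\tilde X_s$ in the drift integral costs $O(h^2)$. The resulting integral differs from $h\bar b$ by a centred term of order $h^{3/2}$. The same replacement in the $dW$ integral costs a centred term of order $h^{3/2}$.

For the $dW^0$ integral we use a consequence of H–4. For square-integrable $U,U'$ on an auxiliary space with expectation $\mathbb E'$,
$$
\begin{aligned}
\big|\sigma_0(t,x+v,\mathrm{Law}(U+U'))&-\sigma_0(t,x,\mathrm{Law}(U))-\partial_x\sigma_0\,v-\mathbb E'[\partial_\mu\sigma_0(U)\,U']\big|\\
&\le C\big(|v|^2+\mathbb E'|U'|^2\big).
\end{aligned} \tag{5.13}
$$
The derivatives are taken at $(t,x,\mathrm{Law}(U))$. This follows by differentiating along the segment.

Let $(X',W')$ be a conditionally independent copy of $(X,W)$ given $W^0$. Apply (5.13) with $v=X_{t+s}-X_t$, $U=X'_t$ and $U'=X'_{t+s}-X_t'$. Up to $O(h)$, the two increments may be replaced by $\sigma_1\bar W_s+\sigma_0V_s$ and its primed version. The term containing $\bar W_s'$ has zero $\mathbb E'$-mean. By (5.13) again, the remaining directional derivatives equal $\Lambda_1^\ell$ and $\Lambda_0^\ell$ up to $O(\sqrt h)$. With H–3, we conclude that
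$$\sigma_0(t+s,X_{t+s},\mu_{t+s})=\sigma_0+\sum_\ell\Lambda_1^\ell\bar W^\ell_s+\sum_\ell\Lambda_0^\ell V^\ell_s+O(h).$$
Integration by parts gives
$$\int_0^h\bar W_s^\ell\,dW^0_{t+s}=\int_0^h(V_h-V_s)\,d\bar W^\ell_s+O(h^{3/2}),$$
with a centred error. This accounts for the last term of (3.4). Finally, the part of $\int g\,d\bar W$ over $[s_Q,h]$ is centred and $O(h^{3/2})$.

Hence $X_{t+h}-X_t-(F+D)(X_t)$ is a perturbation of size $h$, and Lemma 4.2 concludes the proof. ∎

### 5.5. Rate of Convergence of the Scheme

*Proof of Theorem 3.1.* Here $\hat X=\hat Y$ and H–4 is void. Apply Proposition 5.5 with $\varepsilon/2$ in place of $\varepsilon$. ∎

*Proof of Theorem 3.2.* Let $\hat Y^i$ be the copy of $\hat Y$ that uses the same randomness as $\hat X^i$. Put
$$\alpha=h^{1-\varepsilon}+\varphi(N)^{1/2},\qquad u_k=\max_i\big\|\max_{j\le k}|\hat X^i_j-\hat Y^i_j|\big\|_2.$$
Given $W^0$, the variables
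$$\tilde Y^j_{k,s}=\hat Y^j_k+\sigma_1(t_k,\hat Y^j_k,\mu_{t_k})\sqrt s\,\tilde\zeta^j_k+\sigma_0(t_k,\hat Y^j_k,\mu_{t_k})V_s$$
are i.i.d. in $j$. If $\hat Y^j_k$ is replaced by $X_{t_k}$, their conditional law becomes that of $\tilde X_s$. By Proposition 5.5 and $X_{t_k+s}-\tilde X_s=O(h)$, their conditional law is thus within $Ch^{1-\varepsilon}$ of $\mu_{t_k+s}$, in the $L^2$ norm of $\mathcal W_2$. By (2.2), their empirical measure is within $C\alpha$ of $\mu_{t_k+s}$.

Match these points with the atoms of $\hat\nu_{k,s}$, first for $s=0$ and then, using H–2, for $s>0$. This gives
$$
\|\mathcal W_2(\hat\nu_{k,s},\mu_{t_k+s})\|_2\le C(u_k+\alpha). \tag{5.14}
$$

Now consider $\Gamma^i_k(\hat X^i_k,\hat\nu_k)-\Gamma^i_k(\hat Y^i_k,\mu_{t_k+\cdot})$. By (5.14), its drift part has $L^2$ norm at most $Ch(u_k+\alpha)$. The rest is a martingale difference with $L^2$ norm at most $C\sqrt h(u_k+\alpha)$. For the term $\hat I$, this follows by conditioning on $W^0$, the past and the $\tilde\zeta^j_k$, and then using (5.12), (5.14) and
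$$\mathbb E|\hat I(g-g')|^2\le C\int_0^h\mathbb E|(g-g')(s,\bar W_s)|^2\,ds,$$
which is a consequence of part 2 of Lemma 5.4. The other terms are covered by H–2 and (5.12).

Doob's inequality yields $u_k^2\le Ch\sum_{j<k}(u_j^2+\alpha^2)$, and so $u_n\le C\alpha$. The first assertion is (5.14) at $s=0$, whose proof is also valid for $k=n$. For the second, draw each $X^i$ given $(W^0,\hat Y^i)$ from the coupling of Proposition 5.5, independently over $i$. ∎

### 5.6. Lower bounds

*Proof of Theorem 3.3.* For an integer $K\geq1$, put $\delta=K^{-3/2}$ and $\lambda=K\delta$, so that $\delta^3/\lambda^3=\delta^2=K^{-3}$. For $i\in\{0,\dots,K-1\}^3$, let
$$\phi_i(x)=\big(\delta/2-\mathrm{dist}(x,\delta i+\lambda\mathbb Z^3)\big)_+.$$
The sets $\{\phi_i>0\}$ are disjoint, and every signed sum of the $\phi_i$ is allowed in (3.7). With $\mathsf B=(W^1,W^2,W^3)$, put
$$A_i=\int_0^1\phi_i(\mathsf B_s)^2\,ds,\qquad Y_i=\int_0^1\phi_i(\mathsf B_s)\,dW^4_s.$$

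Modulo $\lambda\mathbb Z^3$, the density of $\mathsf B_s$ is at most $C(s^{-3/2}+\lambda^{-3})$. For $s\in[1/2,1]$ it is at least $c\lambda^{-3}$. Hence $\mathbb EA_i\ge c\delta^4$, and for every starting point $x$,
$$\mathbb E_xA_i\le\delta^2\int_0^1\min\big(1,C\delta^3(s^{-3/2}+\lambda^{-3})\big)\,ds\le C\delta^4.$$
The Markov property gives $\mathbb EA_i^2\le C\delta^8$. Given $\mathsf B$, the variable $Y_i$ is $\mathcal N(0,A_i)$. By the Paley–Zygmund inequality there is an absolute constant $c_0\in(0,1)$ such that
$$\mathbb P(|Y_i|\ge c_0\delta^2)\ge c_0.$$
Choose the least $K$ with $K^3\ge4n/c_0$. Then $\delta^2$ is of order $1/n$.

For part 1, run the algorithm on $\phi=0$. For some $i$, it queries $\{\phi_i>0\}$ with probability at most $n/K^3\le c_0/4$. Its output laws for $\phi=0$ and $\phi=\phi_i$ are then within $c_0/4$ in total variation. Test with the $1$-Lipschitz function $\min(|x^4|,c_0\delta^2)$. The two true expectations differ by at least $c_0^2\delta^2$, while those of the outputs differ by at most $c_0^2\delta^2/4$. So one of the two errors is at least $3c_0^2\delta^2/8$.

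For part 2, take $\phi=\sum_i\epsilon_i\phi_i$ with independent fair signs. Then $X^4_1=\sum_i\epsilon_iY_i$. Each query reveals at most one sign, and the unrevealed signs remain independent and fair. The mean squared error, averaged over the signs, is therefore at least
$$\mathbb E\sum_{i\text{ unrevealed}}Y_i^2\ \ge\ c_0^2\delta^4(c_0K^3-n)\ \ge\ \tfrac34c_0^3\delta^2.$$
Some choice of signs attains this bound. ∎

## Appendix A. Auxiliary results

**Lemma A.1.** *Let $v_1,\dots,v_m\in\mathbb R^d$ and $\delta>0$. There are vectors $z_c\in\mathbb R^m$ and numbers $w_c\ge0$, depending measurably on $v_1,\dots,v_c$ only, such that $z_{c,i}=0$ for $i>c$ and*
$$\Big|\sum_iz_{c,i}v_i-v_c\Big|\le\delta,\qquad|z_c|^2\le w_c,\qquad|z_{c,i}|\le w_i,$$
$$\sum_cw_c\le d\,(1+\log m)\log_2\Big(1+\delta^{-2}\sum_i|v_i|^2\Big).$$

*Proof.* We place the indices, in order, into layers $1,2,\dots$, which are initially empty. Let $\mathsf M_l=\delta^2I+\sum_iv_iv_i^\top$, where the sum runs over the current members of layer $l$.

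If $|v_c|\le\delta$, do not place $c$, and set $z_c=0$ and $w_c=0$. Otherwise, place $c$ in the first layer $l$ with $v_c^\top\mathsf M_l^{-1}v_c>1$, and set $w_c=1/l$. Such a layer exists, because an empty one qualifies.

For each $j<l$, define $y^j\in\mathbb R^m$ by $y^j_i=v_i^\top\mathsf M_j^{-1}v_c$ for $i$ in layer $j$, and $y^j_i=0$ otherwise. Then
$$\sum_iy^j_iv_i=v_c-\delta^2\mathsf M_j^{-1}v_c,\qquad|y^j|^2+\delta^2|\mathsf M_j^{-1}v_c|^2=v_c^\top\mathsf M_j^{-1}v_c\le1.$$
Let $z_c$ be the average of $y^1,\dots,y^{l-1}$ and the $c$-th unit vector. These $l$ vectors have disjoint supports, contained in layers $1,\dots,l$. The first three inequalities follow.

Each insertion at least doubles $\det\mathsf M_l$. So each layer has at most $d\log_2(1+\delta^{-2}\sum_i|v_i|^2)$ members. Summing $1/l$ over the members of at most $m$ layers gives the last inequality. ∎

We also use three classical results.

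**(A.2) Strassen's theorem [21].** Let $P,P'$ be probability measures on a Polish space $E$, and let $\mathcal R\subset E\times E$ be closed. Suppose that, for every compact $\mathcal K$,
$$P(\mathcal K)\le P'\{y:(x,y)\in\mathcal R\text{ for some }x\in\mathcal K\}+\delta.$$
Then some coupling of $P$ and $P'$ gives $\mathcal R$ mass at least $1-\delta$.

**(A.3) Matrix square roots [3, 20].** For $d\times K$ matrices $A,B$, and positive semidefinite $d\times d$ matrices $\Sigma,\Sigma'$,
$$|(AA^\top)^{1/2}-(BB^\top)^{1/2}|\le\sqrt2\,|A-B|,\qquad|\Sigma^{1/2}-\Sigma'^{1/2}|^2\le\sqrt d\,|\Sigma-\Sigma'|.$$

**(A.4) Hypercontractivity [19].** Let $\zeta,\zeta'$ be jointly Gaussian standard normal vectors with cross-covariance $\varsigma I$, where $\varsigma\in[0,1]$. If $u$ has no Hermite component of degree at most $r$, then
$$\|\mathbb E[u(\zeta)|\zeta']\|_p\le(\varsigma\sqrt{p-1})^{r+1}\|u(\zeta)\|_2$$
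whenever $\varsigma\sqrt{p-1}\le1$. In Lemma 5.4 this condition excludes only finitely many $n$, for which part 3 follows from part 1.

## References

[1] A. Alfonsi, B. Jourdain, A. Kohatsu-Higa. Pathwise optimal transport bounds between a one-dimensional diffusion and its Euler scheme. *Ann. Appl. Probab.* 24 (2014).

[2] A. Alfonsi, B. Jourdain, A. Kohatsu-Higa. Optimal transport bounds between the time-marginals of a multidimensional diffusion and its Euler scheme. *Electron. J. Probab.* 20 (2015).

[3] H. Araki, S. Yamagami. An inequality for Hilbert–Schmidt norm. *Comm. Math. Phys.* 81 (1981).

[4] W.-J. Beyn, R. Kruse. Two-sided error estimates for the stochastic theta method. *Discrete Contin. Dyn. Syst. Ser. B* 14 (2010).

[5] S. Biswas, C. Kumar, Neelima, G. dos Reis, C. Reisinger. An explicit Milstein-type scheme for interacting particle systems and McKean–Vlasov SDEs with common noise and non-differentiable drift coefficients. *Ann. Appl. Probab.* 34 (2024).

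[6] R. Carmona, F. Delarue. *Probabilistic Theory of Mean Field Games with Applications II.* Springer, 2018.

[7] J. M. C. Clark, R. J. Cameron. The maximum rate of convergence of discrete approximations for stochastic differential equations. In *Stochastic Differential Systems*, Springer, 1980.

[8] A. Cohen, G. Migliorati. Optimal weighted least-squares methods. *SMAI J. Comput. Math.* 3 (2017).

[9] M. B. Cohen, C. Musco, J. Pachocki. Online row sampling. *APPROX/RANDOM*, 2016.

[10] A. B. Cruzeiro, P. Malliavin, A. Thalmaier. Geometrization of Monte-Carlo numerical analysis of an elliptic operator: strong approximation. *C. R. Math. Acad. Sci. Paris* 338 (2004).

[11] A. M. Davie. Pathwise approximation of stochastic differential equations using coupling. Preprint, University of Edinburgh, 2015.

[12] A. M. Davie. KMT theory applied to approximations of SDE. In *Stochastic Analysis and Applications 2014*, Springer.

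[13] S. M. Ermakov, V. G. Zolotukhin. Polynomial approximations and the Monte-Carlo method. *Theory Probab. Appl.* 5 (1960).

[14] G. Flint, T. Lyons. Pathwise approximation of SDEs by coupling piecewise abelian rough paths. arXiv:1505.01298.

[15] N. Fournier, A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields* 162 (2015).

[16] J. Komlós, P. Major, G. Tusnády. An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32 (1975).

[17] R. Kruse, Y. Wu. A randomized Milstein method for stochastic differential equations with non-differentiable drift coefficients. *Discrete Contin. Dyn. Syst. Ser. B* 24 (2019).

[18] K. Kuwada. Duality on gradient estimates and Wasserstein controls. *J. Funct. Anal.* 258 (2010).

[19] E. Nelson. The free Markoff field. *J. Funct. Anal.* 12 (1973).

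[20] R. T. Powers, E. Størmer. Free states of the canonical anticommutation relations. *Comm. Math. Phys.* 16 (1970).

[21] V. Strassen. The existence of probability measures with given marginals. *Ann. Math. Statist.* 36 (1965).
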